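# THE CROSSING NUMBER AND THE GEOMETRY OF ALTERNATING LINK COMPLEMENTS

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

The crossing number $c(K)$ is the most elementary measure of the complexity of a link $K$, and one would like to see it in the hyperbolic structure of $S^3-K$. For alternating links, Lackenby [13] proved that the volume is comparable to the twist number, which counts each maximal row of bigons in the diagram only once. Volume therefore misses the lengths of the twists. In this paper, we show that the missing information lies in the thin part of the complement. The same argument determines, up to a bounded factor, how many tetrahedra are needed to triangulate an alternating knot exterior.

We write $a\lesssim b$ if $a\le Cb$ for a universal constant $C$, and $a\asymp b$ if $a\lesssim b\lesssim a$. Fix $\epsilon$ so that $2\epsilon$ is a Margulis constant. The *thin part* of $S^3-K$ is the set of points that lie on an essential loop of length at most $\epsilon$. Each component $U$ is a cusp, or a tube of some radius $R(U)$ about a closed geodesic. Its *girth* $m(U)$ is the Euclidean length of the meridian on $\partial U$. For a tube, this is $2\pi\sinh R(U)$. For a cusp, we use the meridian of $K$.

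**Theorem 1.** *Let $K$ be a hyperbolic alternating link. Then*
$$c(K)\ \asymp\ {\rm Volume}(S^3-K)+\sum_U m(U),$$
*where $U$ runs over the components of the thin part. If $K$ is a knot, the cusp may be omitted from the sum.*

Thus, for an alternating knot, the volume and the complex lengths of the short geodesics determine the crossing number up to a bounded factor.

Let $\Delta(M)$ be the least number of tetrahedra in a simplicial triangulation of a compact 3-manifold $M$. Allowing singular or ideal triangulations changes it by at most a bounded factor. Let $\Delta(S^3,K)$ be the least number in a triangulation of $S^3$ having $K$ as a subcomplex. Denote the exterior of $K$ by $E_K$ and its double branched cover by $Y_K$.

**Theorem 2.** *Let $K$ be a non-split alternating link other than the unknot. Then*
$$\Delta(S^3,K)\asymp\Delta(Y_K)\asymp c(K).$$
*If $K$ is a knot, then also $\Delta(E_K)\asymp c(K)$.*

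The last assertion fails for links, since the twisted Whitehead links share an exterior. It also fails for general knots, since some torus knot exteriors have triangulations with $O(\log c(K))$ tetrahedra.

The volume estimate of [13] was improved by Agol, Storm and Thurston [2], and Lackenby and Purcell [14] obtained a similar estimate for cusp volume. Both involve only the twist number. Dehn filling theory gives information about the tubes when the twist number is bounded [24], or when every twist is long [11, 20]. Theorem 1 needs neither hypothesis.

The general lower bounds previously available for $\Delta$ come from volume and from torsion in homology [18]. These grow at most logarithmically with the lengths of the twists. Linear bounds were found for certain lens spaces by Jaco, Rubinstein and Tillmann [12] and by Cha [7]. Lackenby and Purcell determined $\Delta$ up to a bounded factor for all lens spaces [16], and for closed fibred hyperbolic 3-manifolds with a given fibre [15]. Their theorem on lens spaces is the two-bridge case of the estimate for $\Delta(Y_K)$, and it receives a new proof here.

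We give three applications.

**Corollary 3.** *If $K$ is a hyperbolic alternating knot whose shortest closed geodesic has length $\ell$, then*
$${\rm Volume}(S^3-K)\lesssim c(K)\lesssim \max(1,1/\ell)\,{\rm Volume}(S^3-K).$$

**Corollary 4.** *If $M$ is obtained by $p/q$ surgery on an alternating knot $K$, with $p$ even, then $c(K)\lesssim\Delta(M)$.*

**Corollary 5.** *The crossing number of any alternating link is at most a universal constant times its ropelength.*

Corollary 5 is the ropelength conjecture for alternating links. Diao [9] proved it for knots. To our knowledge, it was open for links.

The upper bound on the girths is an area estimate for the checkerboard surfaces. The lower bounds use the Atiyah–Patodi–Singer rho invariants of $Y_K$. The idea of bounding $\Delta$ by rho invariants is due to Cha [7], and a relation between signatures and Margulis tubes was found by Davies, Juhász, Lackenby and Tomašev [8]. The $L^2$ invariants used by Cha are averages over characters, in which twists of opposite types can cancel. We instead compute the invariant of every character, up to an error bounded by the twist number. We then construct a character that is nearly trivial on all twists of one type.

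We have not computed the constants. Also, Theorem 1 concerns the thin part as a whole: we do not prove that each individual long twist gives a short geodesic.

## 2. The upper bound on the girths

Let $D$ be a reduced alternating diagram of the hyperbolic link $K$, and let $M=S^3-K$. The diagram is connected and prime, and it has $c=c(K)$ crossings [23]. Its checkerboard surfaces $B$ and $W$ satisfy $\chi(B)+\chi(W)=2-c$.

By Lemma 6 of [13], these surfaces are $\pi_1$-injective, and no essential arc in either is homotopic into a cusp. So we may straighten ideal triangulations of them. This gives proper homotopies from the inclusions to maps $f_B$ and $f_W$, whose domains have total area $2\pi(c-2)$.

**Proposition 6.**
$$\sum_{U\ {\rm tube}}2\pi(\cosh R(U)-1)+\sum_{U\ {\rm cusp}}m(U)\ \le\ 2\pi(c-2).$$

*Proof.* The components $U$ are disjoint. It therefore suffices to bound each term by the total area of $f_B^{-1}(U)$ and $f_W^{-1}(U)$.

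For a cusp, the argument is the one in [1]. Let $S$ be $B$ or $W$, and let $l_S$ be the length of its boundary slope on $\partial U$. For almost every $s$, the preimage under $f_S$ of the torus at depth $s$ in $U$ maps to a cycle homologous to this slope. So it has length at least $e^{-s}l_S$. By the coarea formula, $f_S^{-1}(U)$ has area at least $l_S$.

The two boundary slopes are longitudes. They meet once each time the link component passes through a crossing, and always with the same sign, because $D$ is alternating. If there are $n$ such passages, the slopes differ by $n$ meridians. Hence
$$n\,m(U)\le l_B+l_W,$$
which gives the required bound. For a knot, $n=2c$, and so $m(U)<\pi$.

Now let $U$ be a tube. Choose a lift $\tilde U\subset{\Bbb H}^3$, with stabiliser $\langle\gamma\rangle$. The lifts of $B$ are disjoint planes, dual to the edges of a tree $T_B$. Define $T_W$ likewise.

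The square complex dual to $B\cup W$ is the Dehn complex of $D$. It is a spine of $M$, and it is non-positively curved because $D$ is prime and alternating [5, Chapter II.5]. The hyperplanes of its universal cover correspond to the lifts of $B$ and $W$. By [21], the edge-path distance between two vertices is the number of hyperplanes separating them. This is the sum of the corresponding distances in $T_B$ and $T_W$. So $\gamma$ has an unbounded orbit in one of these trees, say $T_S$, and therefore translates along a line in it.

Let $\tilde S$ be the plane dual to an edge of this line. The two ends of $\tilde U$ lie on opposite sides of $\tilde S$. No non-trivial power of $\gamma$ preserves $\tilde S$.

Let $H\colon S\times[0,1]\to M$ be the straightening homotopy, and lift it to a map $\tilde H$ on $\tilde S\times[0,1]$. The lifts of $U$ are disjoint and locally finite, and the stabilisers of $\tilde S$ and $\tilde U$ intersect trivially. Hence $\tilde H^{-1}(\tilde U)$ projects homeomorphically onto a closed subset of $H^{-1}(U)$. In particular, it is compact.

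The intersection number of $\tilde S$ with the axis of $\gamma$ is therefore $\pm1$ throughout the homotopy. So the part of the straightened plane in $\tilde U$ generates $H_2(\tilde U,\partial\tilde U)$. Projection parallel to the axis maps it onto a totally geodesic meridian disc, and does not increase area. This disc has area $2\pi(\cosh R(U)-1)$. Since this part of $\tilde S$ embeds in $S$, the proposition follows. $\square$

Distinct components of the thin part are a definite distance apart, and the injectivity radius on their boundaries is $\epsilon/2$. Hence
$$\#\{U\}\lesssim {\rm Volume}(M).\tag{1}$$
Also, ${\rm Volume}(M)\lesssim c$ by [13]. As $\sinh R\le(\cosh R-1)+1$, we obtain
$${\rm Volume}(M)+\sum_U m(U)\lesssim c.$$
This is one half of Theorem 1. The bound $m(U)<\pi$ shows that the cusp of a knot may be omitted.

## 3. The lower bound on complexity

A *character* of a closed oriented 3-manifold $Y$ will mean a homomorphism $\alpha\colon H_1(Y)\to{\Bbb R}/{\Bbb Z}$ with finite image. We use the following properties of its rho invariant $\rho(Y,\alpha)$, for which see [3] and [6].

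- It is additive under disjoint union and connected sum, it changes sign with the orientation, and it vanishes when $\alpha=0$.
- If $Y=\partial Z$ for a compact oriented 4-manifold $Z$ over which $\alpha$ extends, then $\rho(Y,\alpha)={\rm sign}(Z)-{\rm sign}_\alpha(Z)$. The last term is the signature with coefficients in the flat line bundle with holonomy $e^{2\pi i\alpha}$.
- Let $q$ be the function of period one with $q(x)=x(1-x)$ on $[0,1]$. Let $Y$ be the circle bundle over $S^2$ with Euler number $e\neq0$, and suppose that $\alpha$ takes the value $x$ on the fibre. With a suitable sign convention for $e$,
$$|\rho(Y,\alpha)-2e\,q(x)|\le1.\tag{2}$$

Note that $q$ is even and 1-Lipschitz.

The next two lemmas are proved in §4. In the second, characters are represented by maps to the classifying space $BA$ of a finite subgroup $A$ of ${\Bbb R}/{\Bbb Z}$.

**Lemma 7.** *For every character $\alpha$ of $Y$, we have $|\rho(Y,\alpha)|\lesssim\Delta(Y)$.*

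**Lemma 8.** *Let $X_1,X_2,X_3$ be compact oriented 3-manifolds with the same boundary, a union of $k$ tori. Suppose that they have maps to $BA$ which agree on the boundary. Then, for the resulting characters,*
$$|\rho(X_1\cup-X_2)+\rho(X_2\cup-X_3)+\rho(X_3\cup-X_1)|\le8k.$$

For a rational homology sphere $Y$, set
$$I(Y)=\max_\alpha\rho(Y,\alpha)-\min_\alpha\rho(Y,\alpha)+\log|H_1(Y)|.$$
The following is the main step. It is proved in §5.

**Theorem 9.** *If $K$ is a non-split alternating link, then $c(K)\lesssim I(Y_K)$.*

We also need two elementary facts. First, Hadamard's inequality, applied to the simplicial boundary matrix, gives
$$\log|{\rm Tor}\,H_1(Y)|\lesssim\Delta(Y).\tag{3}$$

Second, suppose that $X$ is triangulated with $n$ tetrahedra. Fill its boundary tori along simple curves that cross a total of $l$ edges, and call the result $Y$. Then
$$\Delta(Y)\lesssim n+l.\tag{4}$$
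To see this, make the curves normal, subdivide the boundary triangles along them, and cone each tetrahedron from its centre. Then attach a coned disc along each curve, cone off the resulting spheres, and subdivide barycentrically.

*Proof of Theorem 2.* A reduced alternating diagram gives $\Delta(S^3,K)\lesssim c(K)$. Subdividing, and then lifting or removing a regular neighbourhood of $K$, gives $\Delta(Y_K)\lesssim\Delta(S^3,K)$ and $\Delta(E_K)\lesssim\Delta(S^3,K)$. Conversely, Theorem 9, Lemma 7 and (3) give
$$c(K)\lesssim I(Y_K)\lesssim\Delta(Y_K).$$

Now let $K$ be a knot, and let $\hat E$ be the double cover of $E_K$. We claim that every Dehn filling $Y'$ of $\hat E$ satisfies
$$c(K)\lesssim\Delta(Y').\tag{5}$$
We have $H_1(\hat E)=H_1(Y_K)\oplus{\Bbb Z}$, where the second summand is generated by the preimage of the meridian. A lifted longitude bounds a lifted Seifert surface. So $H_1(Y_K)$ is a summand of $H_1(Y')$, and every character $\alpha$ of $Y_K$ vanishes on $\partial\hat E$.

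Hence $\alpha$ extends over $Y'$, and is trivial on both filling solid tori. Apply Lemma 8 to $\hat E$ and these two solid tori. This gives $|\rho(Y_K,\alpha)-\rho(Y',\alpha)|\le8$. By Lemma 7 and (3), $I(Y_K)\lesssim\Delta(Y')$, and (5) follows from Theorem 9.

Finally, lift a minimal triangulation of $E_K$ to $\hat E$. Fill along a curve parallel to an essential simple edge cycle in $\partial\hat E$. By (4), the result has $\Delta(Y')\lesssim\Delta(E_K)$. So $c(K)\lesssim\Delta(E_K)$. $\square$

*Proof of Theorem 1.* It remains to bound $c(K)$ from above. Let $X$ be obtained from $M$ by removing the interiors of the cusps and of the tubes with radius at least 1.

The injectivity radius of $M$ on $X$ has a universal lower bound. The components of $\partial X$ are flat tori with bounded, constant principal curvatures, and they have embedded collars of definite width. So $X$ has uniformly bounded geometry. It is standard that such a manifold has a triangulation whose simplices are uniformly bilipschitz to a fixed simplex [4]. (For thick parts, the construction goes back to Jørgensen and Thurston [24]; see also [8].) This triangulation has bounded valence and $O({\rm Volume}(M))$ tetrahedra.

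The meridian of a removed component $U$ is homotopic in $\partial X$ to an edge cycle of length $O(m(U))$. Replace repeated edges by parallel copies, and resolve the intersections in an oriented way. One component of the resulting multicurve is a simple meridian. It crosses $O(m(U))$ edges.

Now $Y_K$ is obtained from a double cover of $X$ by filling along components of the preimages of these meridians. By Theorem 2 and (4),
$$c(K)\lesssim\Delta(Y_K)\lesssim{\rm Volume}(M)+\sum_U m(U).\qquad\square$$

## 4. The rho invariants of Dehn fillings

We give $BA$ the cell structure of the bar construction. Its $j$-cells are the tuples $(a_0,\dots,a_j)$ of elements of $A$, up to simultaneous translation, with degenerate tuples collapsed. For an integral chain $w$, let $\|w\|$ be the sum of the absolute values of its coefficients. We need the following special case of [7, Theorem 3.9].

**Theorem.** (Cha) *Let $Y$ be a closed oriented 3-manifold triangulated with $n$ tetrahedra, with a simplicial map to $BA$. Suppose that the image of its fundamental cycle is $\partial w$. Then there is a bordism over $BA$ from $Y$ to a manifold with a constant map to $BA$, which has a handle decomposition with at most $195n+975\|w\|$ two-handles.*

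*Proof of Lemma 7.* We average over the image of the character, as Lim [17] does for the $L^2$ invariant of a spherical manifold. Let $A$ be the image of $\alpha$, and let $r=|A|$. Triangulate $Y$ with $n=\Delta(Y)$ tetrahedra. A cocycle representing $\alpha$, together with an ordering of the vertices, defines a simplicial map to $BA$. Let $z$ be the image of the fundamental cycle. The operator
$$h(a_0,\dots,a_j)=\sum_{b\in A}(b,a_0,\dots,a_j)$$
satisfies $\partial h+h\partial=r$ in positive degrees. So $rz=\partial(hz)$, and $\|hz\|\le rn$.

Apply Cha's theorem to $r$ copies of $Y$. The resulting bordism has $O(rn)$ two-handles, so its twisted and untwisted signatures are both $O(rn)$. The character is trivial on its other end. Therefore $r|\rho(Y,\alpha)|\lesssim rn$. $\square$

*Proof of Lemma 8.* We use Wall's construction [25]. Let $\Sigma$ be the common boundary. Form $Z$ from the product of $\Sigma$ with a hexagon, by attaching the manifolds $X_i\times[0,1]$ along alternate sides. Then $\partial Z$ consists of the three closed manifolds in the statement, and the maps to $BA$ extend over $Z$.

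A homology class carried by $X_i\times[0,1]$ can be pushed into $\partial Z$, so it lies in the radical of the intersection form. The quotient of $H_2(Z)$ by these classes embeds in
$$H_2\Big(Z,\ \bigsqcup_i X_i\times[0,1]\Big)\cong H_1(\Sigma)\oplus H_1(\Sigma).$$
This has dimension at most $4k$, with twisted or untwisted coefficients. So both signatures of $Z$ have absolute value at most $4k$. $\square$

We now estimate the rho invariants of a manifold made from a simple piece and some highly twisted solid tori. Fix a finite list of triangulated tori, each with a chosen basis of homology. The constant in the next result depends only on this list.

**Proposition 10.** *Let $Y=X\cup V_1\cup\dots\cup V_k$ be closed and oriented, where the $V_i$ are solid tori. Let $u_i,v_i$ be a basis of $H_1(\partial V_i)$ with $u_i\cdot v_i=1$, and suppose that the meridian of $V_i$ is $u_i+n_iv_i$, where $n_i\neq0$. Suppose that $X$ has a triangulation with $n$ tetrahedra in which each $(\partial V_i,u_i,v_i)$ belongs to the list. Then, for every character $\alpha$,*
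$$\rho(Y,\alpha)=\pm2\sum_i n_i\,q(\alpha(v_i))+O(n),$$
*where the sign depends only on orientation conventions.*

*Proof.* We cannot simply replace $V_i$ by a solid torus with a short meridian, since $\alpha$ would not extend. Instead, we close up many copies of $X$ at once.

Let $A$ be the image of $\alpha$, let $r=|A|$, and let $P$ be a sphere with $r$ holes. Take $r$ copies of $X$. For each $i$, attach a single copy $Q_i$ of $P\times S^1$ to the $r$ copies of $\partial V_i$. Do this so that each oriented boundary circle of $P$ is identified with $u_i$, and the fibre with $v_i$. Call the resulting closed manifold $Y_0$.

Since $r\alpha(u_i)=0$, the map to $BA$ extends over each $Q_i$. Moreover, $Q_i$ has a triangulation with $O(r)$ tetrahedra that matches the given one on its boundary. As $k\lesssim n$, we have $\Delta(Y_0)\lesssim rn$. By Lemma 7,
$$|\rho(Y_0)|\lesssim rn.$$

Let $L_i$ be the union of $-Q_i$ and $r$ copies of $V_i$. Each meridian meets the fibre once. So $L_i$ is the circle bundle over $S^2$ with fibre $v_i$ and Euler number $\pm rn_i$, where the sign is independent of $i$. By (2),
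$$\rho(L_i)=\pm2rn_i\,q(\alpha(v_i))+O(1).$$

Apply Lemma 8 to the copies of $X$, the union of the $-Q_i$, and the copies of the $-V_i$. Their common boundary consists of $rk$ tori. Hence
$$r\rho(Y,\alpha)=\rho(Y_0)+\sum_i\rho(L_i)+O(rk).$$
Dividing by $r$ proves the proposition. $\square$

## 5. The characters of the double branched cover

In this section, we prove Theorem 9. A non-split alternating link is a connected sum of prime alternating links, and their crossing numbers add [19, 23]. The quantity $I(Y_K)$ is also additive under connected sum. So we may assume that $K$ is prime and non-trivial.

By Lemma 4 of [13], $K$ has a prime twist-reduced alternating diagram $D$, with $c=c(K)$ crossings. Let its twists have $c_1,\dots,c_t$ crossings. We regard the standard diagram of a $(2,c)$-torus link as a single twist. Stoimenow [22] proved that the determinant $|H_1(Y_K)|$ of such a diagram is at least $2(1.42)^{t-1}$. Thus
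$$t\lesssim\log|H_1(Y_K)|.\tag{6}$$
The trivial character has rho invariant zero. It therefore suffices to find a character with
$$|\rho(Y_K,\alpha)|\ge c/16-O(t).\tag{7}$$

Colour the regions of $D$ black and white. Let $G$ be the graph with a vertex for each black region and an edge for each crossing. It has no loops. A twist with white bigons gives a family of parallel edges, and we call it *parallel*. A twist with one crossing is also called parallel. A twist with black bigons gives a path whose interior vertices have valence two, and we call it *serial*. Exchanging the colours if necessary, we may assume that at least $c/2$ crossings lie in parallel twists.

Enclose each twist in a ball. The preimage of the $i$th ball in $Y_K$ is a solid torus $V_i$. Let $X$ be the closure of the rest of $Y_K$. The diagram with its twists removed has $O(t)$ vertices, edges and regions. So the complement of the balls has a triangulation with $O(t)$ tetrahedra which contains the remaining arcs of $K$ and is standard on each boundary sphere. We lift this to $X$.

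On the $i$th sphere, the curve encircling the two strands of the twist lifts to a curve $v_i$ on $\partial V_i$. Let $u_i$ be the meridian of the solid torus that we would obtain if the two strands had no crossings. Each half twist lifts to a Dehn twist about $v_i$. So the meridian of $V_i$ is $u_i+n_iv_i$, with $|n_i|=c_i$.

Since $D$ is alternating, all its crossings have the same type relative to the colouring. Hence $n_i$ has the same sign for all parallel twists. Proposition 10 gives
$$|\rho(Y_K,\alpha)|\ \ge\ 2\sum_{\rm parallel}c_i\,q(\alpha(v_i))-2\sum_{\rm serial}c_i\,q(\alpha(v_i))-O(t).\tag{8}$$

Orient the edges of $G$, coherently within each twist. Let $d$ be the coboundary map from functions on the vertices to functions on the edges, and let $d^*$ be its adjoint. The following is the classical correspondence between region colourings and dihedral representations.

**Lemma 11.** *Let $\theta$ be a real function on the vertices of $G$ such that $d^*d\theta$ is integer-valued. Then there is a character $\alpha$ of $Y_K$ such that $\alpha(v_i)=\pm(d\theta)_e$ modulo 1, for every $i$ and every edge $e$ of the $i$th twist.*

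*Proof.* Rotate $d\theta$ through a right angle, to obtain a 1-cochain on the planar dual of $G$. By hypothesis, this is closed modulo 1. So it is the coboundary of a function $\phi$ from the white regions to ${\Bbb R}/{\Bbb Z}$.

Label each edge of $D$ by $\theta(b)+\phi(w)$, where $b$ and $w$ are the regions on its two sides. Because $D$ is alternating, one global choice of sign for $\phi$ makes the two labels on the over-strand agree at every crossing. The two labels on the under-strand then sum to twice this label. The over-strand label differs from either under-strand label by $\pm(d\theta)_e$.

Send the meridian of an arc with label $a$ to the reflection $y\mapsto a-y$ of ${\Bbb R}/{\Bbb Z}$. The Wirtinger relations hold. Words of even length in the meridians map to translations, and squares of meridians map to the identity. So we obtain a homomorphism $\alpha$ from $H_1(Y_K)$ to ${\Bbb R}/{\Bbb Z}$. Its image is finite, since $H_1(Y_K)$ is finite.

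The curve encircling a twist is a product of an over-strand meridian and an under-strand meridian, or their inverses, at any crossing $e$ of that twist. It maps to translation by $\pm(d\theta)_e$. $\square$

*Proof of Theorem 9.* We first choose a function $\psi$ that would make the right-hand side of (8) large. We then approximate it by a function to which Lemma 11 applies.

Assign the value $0$ or $1/2$ to each vertex of $G$ that is not interior to a serial twist. Under a random assignment, each edge of a parallel twist has differently valued endpoints with probability $1/2$. So we may choose the assignment so that at least $c/4$ such edges do. Extend it linearly along the serial twists, and call the result $\psi$. Then $|d\psi|\le1/(2c_i)$ on the $i$th twist if that twist is serial. Summing over edges,
$$\sum_{e\ {\rm parallel}}q((d\psi)_e)\ge\frac c{16},\qquad\sum_{e\ {\rm serial}}q((d\psi)_e)\le\frac t2.\tag{9}$$

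Define an integer-valued function $z$ on the edges as follows. It vanishes on the serial twists. On each parallel twist, its sum is within $1/2$ of the sum of $d\psi$. Let $d\theta$ be the orthogonal projection of $z$ onto the image of $d$. Then $d^*d\theta=d^*z$ is integer-valued, so Lemma 11 provides a character $\alpha$.

Let $\bar z$ be obtained by averaging $z$ over each parallel twist. Then $z-\bar z$ is orthogonal to the image of $d$. So $d\theta$ is also the projection of $\bar z$. On the $i$th twist, of either type, $|\bar z-d\psi|\le1/(2c_i)$. Since $d\psi$ lies in the image of $d$,
$$\|d\theta-d\psi\|_2^2\ \le\ \|\bar z-d\psi\|_2^2\ \le\ \sum_i\frac1{4c_i}\ \le\ \frac t4.$$
By the Cauchy–Schwarz inequality, $\|d\theta-d\psi\|_1\le\sqrt{ct}/2$.

As $q$ is even and 1-Lipschitz, (8) and (9) now give
$$|\rho(Y_K,\alpha)|\ \ge\ \frac c8-\sqrt{ct}-O(t).$$
Finally, $\sqrt{ct}\le c/16+4t$. This proves (7), and with (6), the theorem. $\square$

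## 6. Applications: short geodesics, surgery and ropelength

*Proof of Corollary 3.* Let $U$ be a tube. Each point of the boundary of a lift of $U$ is moved a distance $\epsilon$ by some non-trivial power of the core. This power has translation length at least $\ell$, so
$$\sinh(\epsilon/2)\ge\sinh(\ell/2)\cosh R(U).$$
Hence $m(U)\lesssim1/\ell$. The corollary follows from Theorem 1 and (1). $\square$

*Proof of Corollary 4.* Since $p$ is even, the double cover $\hat E\to E_K$ extends to an unbranched double cover $Y'\to M$. Here $Y'$ is a Dehn filling of $\hat E$. By (5), $c(K)\lesssim\Delta(Y')\le2\Delta(M)$. $\square$

Recall that the *ropelength* of a link is the least length of a representative having an embedded normal tube of radius one.

*Proof of Corollary 5.* By treating the split components separately, we may assume that $K$ is non-split and non-trivial. It has a representative in the cubic lattice with $L$ edges, where $L$ is at most a constant times its ropelength [10]. By Theorem 2, it suffices to show that $\Delta(S^3,K)\lesssim L$.

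No plane separates $K$. So $K$ lies in the interior of a lattice cube whose side is $O(L)$ and is a power of two. Starting with this cube, repeatedly divide into eight every cube that meets $K$ and has side greater than one.

Consider a cube $Q$ of side $s$ that is divided, and let $3Q$ be the concentric cube of side $3s$. For each $s$, only boundedly many such cubes have $K\subset3Q$. For any other, $K$ meets the boundary of every concentric cube between $Q$ and $3Q$, because $K$ is non-split. So $K\cap3Q$ has length at least $s$. The cubes $3Q$ of a given size have bounded overlap. Hence $O(L/s+1)$ cubes of side $s$ are divided. Summing over powers of two, the process ends with $O(L)$ cubes.

These cubes determine a cell decomposition in which each vertex meets boundedly many cells. All the cubes meeting $K$ have side one, so $K$ lies in the 1-skeleton. Subdivide barycentrically, and cone off the boundary of the original cube. The result is a triangulation of $S^3$ with $O(L)$ tetrahedra that contains $K$ as a subcomplex. $\square$
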